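\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\II}{I\!I}
\newcommand{\III}{I\!I\!I}
\newcommand{\HH}{\mathbb{H}}

\title[Bending and volume]{Convex hyperbolic manifolds are the manifolds of least volume with their bending}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The convex core of a convex co-compact hyperbolic 3-manifold has least volume among the Riemannian domains of scalar curvature at least $-6$ whose boundary is bent at least as much as its pleating lamination, and it is the only convex minimizer. The same comparison holds for every hyperbolic manifold with smooth, strongly convex boundary of genus at least 2. As a consequence, hyperbolic manifolds with convex polyhedral boundary of genus at least 2 are determined by their dihedral angles.
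\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Throughout the paper, $\bar M$ is a compact, connected, oriented 3-manifold whose interior carries a convex co-compact hyperbolic metric. Its boundary $S$ is non-empty, with components of genus at least 2. Unless the metric is Fuchsian, its convex core $C$ is homeomorphic to $\bar M$. The boundary of $C$ is intrinsically hyperbolic and is bent along a measured lamination, the \emph{pleating lamination}. The laminations that occur were characterized by Bonahon and Otal \cite{BO} and by Lecuire \cite{Le}. Their uniqueness property, conjectured by Thurston, is the following.

\begin{theorem}[Dular--Schlenker \cite{DS1}]\label{tm:DS}
Two non-Fuchsian convex co-compact metrics on the interior of $\bar M$ with the same pleating lamination are isotopic.
\end{theorem}

Dular extended this to one-sided degenerate surface groups \cite{Du1} and to geometrically finite manifolds \cite{Du2}. Dular and Schlenker then proved its infinitesimal version, and the analogous statement for the induced metric \cite{DS2}. In all these results the two manifolds being compared are hyperbolic, and their boundaries have no vertices. We go beyond each of these restrictions.

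\subsection{Results}

We write $R$ for the scalar curvature and $H$ for the trace of the shape operator of a boundary, with $H\geq 0$ for convex domains. The mean curvature gives a way to compare the bending of any Riemannian domain with a lamination.

\begin{definition}\label{df:bent}
Let $l$ be a measured lamination on $S$. A smooth metric on $\bar M$ is \emph{$l$-bent} if $H\geq 0$ and $\int_\gamma H\,ds\geq i(l,\gamma)$ for every closed curve $\gamma$ in $S$.

More generally, a compact subset $D$ of a Riemannian 3-manifold $(X,g)$, marked by a homeomorphism $f:\bar M\to D$, is \emph{$l$-bent} if $f$ is a uniform limit of smooth embeddings $f_n:\bar M\to X$ such that the metrics $g_n=f_n^*g$ are uniformly bi-Lipschitz to a fixed one and satisfy, for some $\epsilon_n\to 0$,
$$H+\epsilon_n>0\quad\text{and}\quad \int_\gamma (H+\epsilon_n)\,ds\geq i(l,\gamma)\ \text{ for every closed curve $\gamma$ in $S$.}$$
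\end{definition}

A convex core with pleating lamination $l$ is $l$-bent, see Section \ref{ssc:cores}.

\begin{theorem}\label{tm:main}
Let $C$ be the convex core of a non-Fuchsian convex co-compact metric on the interior of $\bar M$, with pleating lamination $l$. If $D$ is $l$-bent and $R\geq -6$ on $D$, then
$$\vol(D)\geq \vol(C).$$
If equality holds and $D$ is locally convex, then $D$ is isometric to $C$ as a marked manifold.
\end{theorem}

Applied in both directions to two convex cores with the same lamination, this statement is Theorem \ref{tm:DS}. In general $D$ need not have constant curvature, and its boundary need not be pleated. When $l=0$ the inequality is due to Agol, Storm and Thurston \cite{AST}. Our proof of the inequality does not use Theorem \ref{tm:DS}. The equality case uses it, as well as \cite{DS2}.

The comparison is not special to convex cores. We call \emph{strongly convex manifold} a hyperbolic metric on $\bar M$ for which the boundary is smooth, with positive definite shape operator. Its bending is described by its third fundamental form. Given metrics $h,k$ on $S$, let $b(h,k)$ be the positive $h$-self-adjoint operator $b$ such that $k=h(b\,\cdot,b\,\cdot)$.

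\begin{theorem}\label{tm:smooth}
Let $\Omega=(\bar M,g_0)$ be a strongly convex manifold, with third fundamental form $k$. Let $g$ be a metric on $\bar M$ such that $R\geq -6$ and $H\geq \tr b(g|_S,k)$. Then $\vol(g)\geq\vol(\Omega)$, and equality implies that $g$ is isotopic to $g_0$.
\end{theorem}

Nothing is assumed on the induced metric of $g$, nor on the sign of the curvature of $\partial\Omega$. Boundary conditions of this type appear in the Euclidean rigidity theorems of Lott \cite{Lo} and Brendle \cite{Br}, which are proved with spinors.

Because positive boundary curvature is allowed, we can also treat vertices. A \emph{polyhedral metric} on $\bar M$ is a metric locally modelled on convex polyhedra of $\HH^3$, whose faces lift to compact convex polygons in the universal cover. Its edges define a cell decomposition of $S$.

\begin{theorem}\label{tm:poly}
Two polyhedral metrics on $\bar M$ with the same cell decomposition and the same dihedral angles are isotopic.
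\end{theorem}

The vertices can have any valence, and the angles any values in $(0,\pi)$. This is Stoker's problem for manifolds. The local statement is known \cite{MM,Mo,We}, and the trivalent case follows from Prosanov's work on dual metrics \cite{Pr}. For polyhedra in $\HH^3$, the global statement was recently proved by Li and Xiang \cite{LX} by a continuation method.

\subsection{Main ideas of the proof}

For a metric $g$ on a compact 3-manifold and a function $u\geq 0$ in $H^1$, set
$$Y(g,u)=-\int\Big(2|\nabla u|^2+\frac R4u^2+\frac12u^6\Big)dv-\frac12\int_\partial Hu^2\,da.$$
If $g$ is a metric on $\bar M$, $\eta>0$ a smooth function on $S$, and $h$ a metric with $g|_S=w^2h$, set
$$Z(g,\eta,h)=\sup_u\Big\{Y(g,u)+\frac12\int_S\eta u^2da_g-\frac12\int_S(u\sqrt w-1)^2da_h\Big\}-\frac12\int_S\eta w\,da_h.$$
Finally let $F(h,k)=\int_S\tr b(h,k)\,da_h$. The three theorems come from one inequality.

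\begin{lemma}\label{lm:key}
Let $\Omega$ be a strongly convex manifold with third fundamental form $k$. Let $g,\eta,h$ be as above, and assume that
\begin{equation}\label{eq:gauss}
(1+K_h)\,da_h=da_k.
\end{equation}
Then $Z(g,\eta,h)\geq \vol(\Omega)-\frac12F(h,k)$.
\end{lemma}

Each conformal class contains exactly one solution $h$ of \eqref{eq:gauss}. Indeed, for $h=e^{2v}h_0$ the equation is $\Delta v=e^{2v}-f$, where $f$ has positive integral on each component of $S$, and it is solved by minimizing a strictly convex, coercive functional.

To prove Lemma \ref{lm:key} we enlarge $h$ and $k$ until they become the first and third fundamental forms of one hyperbolic manifold. A piecewise smooth path $(q_\tau)$ of metrics on $S$ is \emph{increasing} if $\partial_\tau q_\tau=2q_\tau(P\,\cdot,\cdot)$ with $P$ positive definite. When $1\pm K>0$ along the path, we set
$$L_\pm(q_\bullet)=\int d\tau\int_S\sqrt{(1\pm K)\det P}\;da.$$

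\subsubsection{Enlarging the induced metric}

The \emph{dual volume} of a strongly convex manifold is $V^*(\Omega)=\vol(\Omega)-\frac12\int_SH\,da$.

\begin{lemma}\label{lm:ext}
Let $(h_\tau)$ be an increasing path with $K>-1$ from $h$ to the induced metric on the boundary of a strongly convex manifold $\Omega'$. Then $Z(g,\eta,h)\geq V^*(\Omega')+L_+(h_\bullet)$.
\end{lemma}

The proof attaches to $(\bar M,g)$ a collar with $R=-6$, by the method of Bartnik and Shi--Tam \cite{Ba,ST,SWW}, and applies Perelman's volume comparison. The quantity that is monotone along the collar is a quasi-local form of the volume-renormalized mass of \cite{DKM}. For spherical boundaries with a prescribed metric, comparisons combining volume and total mean curvature are studied in \cite{SV}.

\subsubsection{Enlarging the third fundamental form}

\begin{lemma}\label{lm:dual}
Let $(k_\tau)$ be an increasing path with $K<1$ from the third fundamental form of a strongly convex manifold $\Omega$ to that of a strongly convex manifold $\Omega'$. Then $\vol(\Omega')\geq\vol(\Omega)+L_-(k_\bullet)$.
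\end{lemma}

\subsubsection{Choosing the paths}

\begin{lemma}\label{lm:paths}
Let $h,k$ be metrics on $S$ satisfying \eqref{eq:gauss} and $K_k<1$, and let $\epsilon>0$. There are a strongly convex manifold $\Omega'$, an increasing path $(h_\tau)$ with $K>-1$ from $h$ to its induced metric, and an increasing path $(k_\tau)$ with $K<1$ from $k$ to its third fundamental form, such that
$$L_+(h_\bullet)+L_-(k_\bullet)\geq\frac12\int_{\partial\Omega'}H\,da-\frac12F(h,k)-\epsilon.$$
\end{lemma}

This is the main step. If $b(h,k)$ satisfied the Codazzi equation, equidistant surfaces would provide the paths. In general we keep the formulas of the equidistant flow, but let the time depend on the point. It solves an elliptic equation for $h$ and a parabolic equation for $k$.

Adding the three inequalities proves Lemma \ref{lm:key}.

\subsection{Further questions}

We prove the equality case of Theorem \ref{tm:main} only for locally convex domains. We also do not prove the natural common generalization of Theorems \ref{tm:DS} and \ref{tm:poly}, which would say that the convex hull of a finite set in a convex co-compact manifold is always determined by its pleating lamination. Such a lamination can have both edges ending at vertices and recurrent leaves, and we lack a local rigidity theorem in that generality.

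\section{Background material}

\subsection{Strongly convex manifolds}\label{ssc:convex}

A surface with induced metric $I$ and shape operator $B$ has $\II=I(B\,\cdot,\cdot)$ and $\III=I(B\,\cdot,B\,\cdot)$. In a hyperbolic manifold, if $B>0$, then $1+K_I=\det B$, $1-K_{\III}=1/\det B$ and $F(I,\III)=\int H\,da$. A compact hyperbolic manifold with locally convex boundary embeds canonically as a convex subset of a convex co-compact one \cite[I.2.4]{CEG}.

\begin{theorem}[Schlenker {\cite[Theorem 0.2]{Sch}}]\label{tm:sch}
A metric on $S$ is the third fundamental form of a strongly convex manifold if and only if $K<1$ and its closed geodesics that are contractible in $\bar M$ have length greater than $2\pi$. This manifold is unique up to isotopy.
\end{theorem}

The proof in \cite{Sch} uses an inverse function theorem, and shows that the manifold depends smoothly on the metric.

We also use Epstein surfaces, see \cite{KS1}. Let $q$ be a metric on $S$. By the Ahlfors--Bers theorem, there is a convex co-compact structure with conformal boundary $[q]$. It is exhausted by strongly convex domains $\Omega_r$, for $r$ large, whose boundaries satisfy
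\begin{equation}\label{eq:epstein}
I_r=e^{2r}q+O(1),\qquad \III_r=e^{2r}q+O(1)\qquad\text{in }C^\infty.
\end{equation}

\subsection{Convex cores}\label{ssc:cores}

Let $C$ be a non-Fuchsian convex core, with induced metric $m$ and pleating lamination $l$. Its complement is foliated by surfaces of constant curvature $K\in(-1,0)$, which bound strongly convex domains $C_K$ \cite{La1}. As $K\to-1$, these domains decrease to $C$ and their induced metrics converge to $m$. Their third fundamental forms $\III_K$ satisfy
\begin{equation}\label{eq:III}
\ell_{\III_K}(\gamma)\geq i(l,\gamma),\qquad \ell_{\III_K}(\gamma)\to i(l,\gamma)
\end{equation}
for every closed curve $\gamma$, where $\ell$ is the length of the geodesic representative; see \cite{Bel} and \cite[\S2.4]{DS1}. By convexity, the surfaces $\partial C_K$ are uniformly Lipschitz graphs over a fixed smooth surface, and $H^2I\geq\III$ on them. So the $C_K$ are $l$-bent, and so is $C$.

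We need three more facts about the space of non-Fuchsian convex co-compact structures.
\begin{enumerate}
\item[(a)] The map sending a structure to $m$ is a local $C^1$ diffeomorphism to Teichm\"uller space \cite[Theorem 1.2]{DS2}.
\item[(b)] The first variation of $V^*(C)=\vol(C)-\frac12\ell_m(l)$ is $-\frac12\,d\ell(l)(\dot m)$, where $d\ell(l)$ is the differential of the length of the fixed lamination $l$ \cite{KS2,Maz}.
\item[(c)] At each point of Teichm\"uller space, the map $l\mapsto d\ell(l)$ is injective \cite{Th,KS2}.
\end{enumerate}

\subsection{Closed manifolds}

\begin{theorem}[Perelman \cite{Pe}, see \cite{AST}]\label{tm:per}
On a closed hyperbolic 3-manifold, every metric with $R\geq-6$ has volume at least the hyperbolic volume.
\end{theorem}

\begin{lemma}\label{lm:brooks}
Let $W$ be a compact smooth convex domain in a convex co-compact manifold $(X,g_X)$. There are hyperbolic metrics $g_j\to g_X$ in $C^\infty(W)$ such that a finite cover of $(W,g_j)$ embeds isometrically in a closed oriented hyperbolic manifold.
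\end{lemma}

\begin{proof}
By Brooks' theorem \cite{Bro}, the group of $X$ has arbitrarily small quasiconformal deformations $\Gamma_j$ that are contained in co-compact lattices. They give the metrics $g_j$. Let $\Lambda_j$ be a torsion-free, orientation-preserving subgroup of finite index in the lattice. Finitely generated subgroups of $\Lambda_j$ are separable \cite{Ag}. So, by \cite{Sc}, each compact subset of $\HH^3/(\Gamma_j\cap\Lambda_j)$ embeds in a finite cover of $\HH^3/\Lambda_j$.
\end{proof}

\subsection{The functional $Y$}

The conformal transformation laws of $R$ and $H$ give $Y(\phi^4g,u)=Y(g,\phi u)$. Moreover
\begin{equation}\label{eq:YQ}
Y(g,u)=\vol(g)-Q(g,u)-\frac14\int(R+6)u^2dv-\frac12\int_\partial Hu^2da,
\end{equation}
where
$$Q(g,u)=\int\Big(2|\nabla u|^2+\frac12(u^2-1)^2(u^2+2)\Big)dv\ \geq\ \|u-1\|_{H^1}^2.$$

\section{Extensions}

In this section we prove Lemma \ref{lm:ext}.

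\subsection{Conformal gluing}

\begin{lemma}\label{lm:glue}
Let $N$ be a closed hyperbolic 3-manifold, and let $N'$ be obtained by cutting $N$ along a closed two-sided surface $\Sigma$. Let $g$ be a smooth metric on $N'$ that induces conformal metrics on the two copies of $\Sigma$. There is $u\geq0$ in $H^1(N')$ such that $u^4g$ induces the same metric on both copies, and $Y(g,u)\geq\vol(N)$.
\end{lemma}

\begin{proof}
Suppose first that $\Sigma$ is empty. By Theorem \ref{tm:per} and scaling, $N$ has no metric with $R\geq0$. So some conformal metric $u^4g$ has $R=-6$, and $Y(g,u)=\vol(u^4g)\geq\vol(N)$.

In general, by conformal covariance we can assume that the two induced metrics agree. Near $\Sigma$ we then have $g=dt^2+q_t$, with $q_t$ continuous, and smooth on each side of $t=0$. As in \cite{Mi}, replace $q_t$ by its convolution in $t$ with a mollifier $\psi_\delta$, and interpolate with a fixed cut-off function. The resulting smooth metrics $g_\delta$ converge uniformly to $g$. The only term of the scalar curvature that contains $\partial_t^2q_t$ is $-\tr_{q_t}\partial_t^2q_t$. Hence
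$$R_{g_\delta}=2(H_1+H_2)\psi_\delta(t)+r_\delta,$$
where $H_1,H_2$ are the mean curvatures of the two copies of $\Sigma$, and $r_\delta$ is uniformly bounded and converges to $R_g$ off $\Sigma$.

Choose $u_\delta$ with $Y(g_\delta,u_\delta)\geq\vol(N)$. For each $a>0$, the trace inequality gives $\int\psi_\delta u^2\leq a\|\nabla u\|_2^2+C_a\|u\|_2^2$, uniformly in $\delta$. So the $u_\delta$ are bounded in $H^1$, and a subsequence has a weak limit $u$. By the same inequality and Rellich's theorem, the terms of $Y$ in $u^2$ converge. The other two terms are weakly upper semicontinuous. Thus $Y(g,u)\geq\vol(N)$.
\end{proof}

\subsection{The collar}

Let $\tau\in[0,T]$ be the parameter of the path. Let $(X,g_X)$ be the complete manifold containing $\Omega'$, and let $\Omega^r$ be the $r$-neighborhood of $\Omega'$. Extend the path by taking for $h_{T+r}$ the induced metric on $\partial\Omega^r$.

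Consider a metric $g_E=\phi^2d\tau^2+h_\tau$ on $S\times[0,\infty)$. The slices have shape operator $P/\phi$ and mean curvature $H_E=p/\phi$, where $p=\tr P$. By the Gauss and Riccati equations, $R=-6$ if and only if
\begin{equation}\label{eq:riccati}
\partial_\tau H_E=-\Delta\phi+(K+3)\phi-\frac{p^2-\det P}{\phi},
\end{equation}
that is,
$$p\,\partial_\tau\phi=\phi^2\Delta\phi-(K+3)\phi^3+(\partial_\tau p+p^2-\det P)\phi.$$
We solve this with $H_E=\eta w$ at $\tau=0$. At each corner of the path we restart the equation so that $H_E$ is continuous. Since $K+3>0$, the maximum principle keeps $\phi$ between positive constants on bounded intervals. So the solution exists for all $\tau$ \cite{LSU}.

For $\tau=T+r$ the constant $1$ is a solution, so the equation is $p\,\partial_\tau\phi=\phi^2\Delta\phi+(K+3)(\phi-\phi^3)$. As $(K+3)/p\to3/2$, comparison with an ordinary differential equation gives $\phi-1=O(e^{-5r/2})$. If $H_X$ is the mean curvature of $\partial\Omega^r$ in $X$, we therefore have
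\begin{equation}\label{eq:decay}
H_E-H_X=O(e^{-5r/2}),\qquad\text{while}\quad\area(\partial\Omega^r)=O(e^{2r}).
\end{equation}

Let $\mu(\tau)=\vol(S\times[0,\tau])-\frac12\int_SH_E\,da_{h_\tau}$. By \eqref{eq:riccati},
$$\mu'=-\frac12\int_S\Big((1+K)\phi+\frac{\det P}\phi\Big)da\leq-\int_S\sqrt{(1+K)\det P}\,da.$$
For $\tau=T+r$, the same computation with $\phi=1$ shows that the right-hand side is the derivative of $V^*(\Omega^r)$. Set $E_r=S\times[0,T+r]$. Integrating and using \eqref{eq:decay}, we find that, as $r\to\infty$,
\begin{equation}\label{eq:mass}
\vol(\Omega^r)-\vol(E_r)\geq V^*(\Omega')+L_+(h_\bullet)+\frac12\int_S\eta w\,da_h-o(1).
\end{equation}

\subsection{Closing up}

\begin{proof}[Proof of Lemma \ref{lm:ext}]
Fix $r$, and apply Lemma \ref{lm:brooks} to $W=\Omega^{r+1}$. A cover of $(W,g_j)$, of degree $d$, embeds in a closed manifold $N$. On $A=\overline{W\setminus\Omega^r}$ choose metrics $\tilde g_j\to g_X$, equal to $g_X$ near $\partial\Omega^r$ and to $g_j$ near $\partial W$.

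We change the metric of $N$ as follows. On the cover of $A$ we use $\tilde g_j$. The cover of $\Omega^r$ is replaced by the corresponding cover of $(\bar M,g)\cup(E_r,g_E)$. This does not change the topology. Apply Lemma \ref{lm:glue}, cutting along the slices over $0$, over $T+r$ and over the corners of the path.

By \eqref{eq:YQ}, the complement of the cover of $W$ contributes at most its volume to $Y$. On the cover of $W$, replace the function by its root mean square over each fibre. This preserves the matching conditions and the terms in $u^2$. By the Cauchy--Schwarz and Jensen inequalities, it does not increase $\int|\nabla u|^2$ or $\int u^6$. We obtain functions $u,v,z$ on $\bar M,E_r,A$, with $v=u\sqrt w$ on $S\times\{0\}$ and $z=v$ on $\partial\Omega^r$. The boundary terms at the corners cancel. Dividing by $d$ and using \eqref{eq:YQ} gives
$$Y(g,u)+\frac12\int_S\eta u^2da_g+\vol(E_r)-Q(g_E,v)+\vol(A,\tilde g_j)+e\ \geq\ \vol(W,g_j),$$
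where
$$e=-Q(\tilde g_j,z)-\frac14\int_A(R_{\tilde g_j}+6)z^2dv+\frac12\int_{\partial\Omega^r}(H_X-H_E)z^2da.$$

The trace inequality on $A$ holds with a constant independent of $r$. Using $z^2\leq2+2(z-1)^2$ and \eqref{eq:decay}, we see that $e\leq o(1)$ when first $j\to\infty$ and then $r\to\infty$.

Next, the area element of $h_\tau$ increases with $\tau$, and the lines $\{x\}\times[0,T+r]$ have length at least $1$ for large $r$. The inequality $\int_0^1(f'^2+f^2)\geq\frac12f(0)^2$ on each line gives
$$Q(g_E,v)\geq\frac12\int_S(u\sqrt w-1)^2da_h.$$
Hence $Z(g,\eta,h)+\frac12\int_S\eta w\,da_h\geq\vol(\Omega^r)-\vol(E_r)-o(1)$, and \eqref{eq:mass} concludes the proof.
\end{proof}

\section{Third fundamental forms}

\begin{proof}[Proof of Lemma \ref{lm:dual}]
We first check that every $k_\tau$ satisfies the conditions of Theorem \ref{tm:sch}. Let $\hat S$ be the boundary of the universal cover of $\bar M$. Suppose that some $(\hat S,k_\tau)$ has a closed geodesic of length at most $2\pi$. By co-compactness there is a first such time $\tau_0$, and $\tau_0>0$.

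The two halves of that geodesic are distinct segments of length at most $\pi$ with the same endpoints. Since $K<1$, they have no conjugate points, so they persist for $\tau$ slightly smaller than $\tau_0$. Their lengths are then less than $\pi$, by the first variation formula. But for $\tau<\tau_0$, Klingenberg's lemma says that the injectivity radius of $(\hat S,k_\tau)$ is at least $\pi$. This is a contradiction.

So $k_\tau$ is the third fundamental form of a piecewise smooth family $\Omega_\tau$ joining $\Omega$ to $\Omega'$. The Schl\"afli formula \cite{RS} reads $2\vol'=\int_S(H'+\frac12\langle I',\II\rangle)da_I$. Differentiating $H=\tr(I^{-1}\II)$ and $\III=\II\,I^{-1}\II$ shows that the integrand equals $\frac12\tr(\II^{-1}\III')=\tr(BP)$. Both $B$ and $P$ are positive and self-adjoint for $\III$, so
$$\vol'\geq\int_S\sqrt{\det B\det P}\,da_I=\int_S\sqrt{(1-K_{\III})\det P}\,da_{\III}.\qedhere$$
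\end{proof}

\section{Paths}

In this section we prove Lemma \ref{lm:paths}. Let $b=b(h,k)$. For a function $t\geq0$ on $S$, define
$$h[t]=h\big((\cosh t+b\sinh t)^2\,\cdot,\cdot\big),\qquad k[t]=h\big((\sinh t+b\cosh t)^2\,\cdot,\cdot\big).$$
Let $\alpha[t]$ and $\beta[t]$ be their area forms. We write $\omega(q)=K_q\,da_q$ for the curvature form of a metric $q$, and $\omega_0=\omega(h)$. Expanding the determinants and using \eqref{eq:gauss} gives
\begin{equation}\label{eq:ab}
\beta[t]-\alpha[t]=\omega_0,\qquad \int_S\int_0^{t(x)}(\alpha[s]+\beta[s])\,ds=\frac12F(h[t],k[t])-\frac12F(h,k).
\end{equation}
For the second identity, note that the integrand of $F(h[t],k[t])$ is $\big((1+\det b)\sinh2t+\tr b\cosh2t\big)da_h$.

If $t$ depends on a parameter and $\dot t>0$, both paths are increasing. We have $\det P=\dot t^2\beta/\alpha$ for $h[t]$, and $\det P=\dot t^2\alpha/\beta$ for $k[t]$. So the integrands of $L_+$ and $L_-$ are respectively
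\begin{equation}\label{eq:integrands}
\dot t\sqrt{(\alpha+\omega(h[t]))\,\beta}\qquad\text{and}\qquad\dot t\sqrt{\rho[t]}\;\alpha,\qquad\text{where}\quad\rho[t]=\frac{\beta[t]-\omega(k[t])}{\alpha[t]}.
\end{equation}
The curvature of $k[t]$ is less than $1$ exactly when $\rho[t]>0$. In the next two lemmas we can assume that $S$ is connected.

\subsection{An elliptic family}

\begin{lemma}\label{lm:ell}
Let $q[t]$ be either $h[t]$ or $k[t]$. There is a family of functions $(t_\lambda)_{\lambda\geq0}$ such that $t_0=0$, $\partial_\lambda t_\lambda>0$ and $\omega(q[t_\lambda])=\omega(q[0])$. Moreover $t_\lambda-\lambda$ is a smooth function of $(x,e^{-2\lambda})\in S\times[0,1]$.
\end{lemma}

\begin{proof}
Put $y=e^{-2t}$. An orthonormal coframe for $q[t]$ is obtained from one for $h$ by applying $\frac12e^t\big(1+b\pm y(1-b)\big)$. The operator in parentheses is positive for all $y\in[0,1]$. The connection form of a coframe is linear in its first derivatives, and is unchanged when the coframe is multiplied by a constant. Therefore
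\begin{equation}\label{eq:div}
\omega(q[t])-\omega(q[0])=-\dive_h\big(\mathcal A(x,y)\nabla t+\mathcal B(x,y)\big)\,da_h,
\end{equation}
with $\mathcal A,\mathcal B$ smooth on $S\times[0,1]$.

Write $\partial_tq=2q(P_0\,\cdot,\cdot)$ and $T_0=(\tr P_0)\,\mathrm{id}-P_0$. Then $T_0$ is positive, uniformly in $y$. By the variation formula for the curvature, the linearization of \eqref{eq:div} is
$$u\mapsto-\dive_q\dive_q(uT_0)\,da_q.$$
In particular $\mathcal A$ is uniformly elliptic. Up to sign, this linear operator is the adjoint of $f\mapsto\langle T_0,\Hess f\rangle$, whose kernel consists of the constants. So its image consists of the forms of integral zero. By the Krein--Rutman theorem, its kernel is spanned by a positive function.

We require $t_\lambda$ to have mean $\lambda$ with respect to $da_h$. The implicit function theorem then continues the solution $t_0=0$, with $\partial_\lambda t_\lambda>0$, so that $y$ stays in $(0,1]$. The function $t_\lambda-\lambda$ has mean zero, and solves a uniformly elliptic equation in divergence form with bounded coefficients. By the energy, De Giorgi--Nash and Schauder estimates \cite{GT}, it is bounded in every $C^j$, uniformly in $\lambda$. So the family exists for all $\lambda$.

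Finally, the equation for $\sigma=t-\lambda$ depends smoothly on $\varepsilon=e^{-2\lambda}\in[0,1]$, because $y=\varepsilon e^{-2\sigma}$. For $\varepsilon=0$ it is a Poisson equation, with a unique solution of mean zero. Hence $t_\lambda-\lambda$ converges to that solution, and the implicit function theorem gives smoothness at $\varepsilon=0$.
\end{proof}

\subsection{A parabolic family}

\begin{lemma}\label{lm:par}
The equation $\partial_\tau s_\tau=\rho[s_\tau]$, with $s_0=0$, has a solution for all $\tau\geq0$. It satisfies $\rho[s_\tau]>0$, and $s_\tau-\tau$ converges in $C^\infty$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:div} the equation is parabolic. The function $\partial_\tau s_\tau$ solves the linearized equation, and is initially positive since $K_k<1$. So it stays positive.

Let $(t_\lambda)$ be given by Lemma \ref{lm:ell} for $k[t]$. Since $\beta[t]$ increases with $t$,
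$$\rho[t_\lambda]=\frac{\beta[t_\lambda]-\omega(k)}{\alpha[t_\lambda]}>0,\qquad\text{and}\qquad\frac{\rho[t_\lambda]}{\partial_\lambda t_\lambda}=1+O(e^{-2\lambda}).$$
Let $\lambda_-(\tau)$ and $\lambda_+(\tau)$ start at $0$, with derivatives equal respectively to the minimum and the maximum over $S$ of this ratio. Then $t_{\lambda_-}$ is a subsolution, $t_{\lambda_+}$ is a supersolution, and $\lambda_\pm=\tau+O(1)$. So $\sigma=s_\tau-\tau$ is bounded.

By \eqref{eq:ab}, $\partial_\tau\sigma=(\omega_0-\omega(k[s_\tau]))/\alpha[s_\tau]$. In the time variable $\theta=1-e^{-2\tau}\in[0,1)$ this becomes
$$\frac12e^{2\sigma}\det\big(1+b+y(1-b)\big)\,\partial_\theta\sigma\;da_h=\dive_h(\mathcal A\nabla\sigma+\mathcal B)\,da_h+\omega_0-\omega(k),$$
with $y=(1-\theta)e^{-2\sigma}\in(0,1]$. This quasilinear equation is uniformly parabolic, with coefficients smooth up to $\theta=1$. Bounded solutions satisfy uniform estimates of all orders \cite[Chapter V]{LSU}. So $\sigma$ extends smoothly to $\theta\in[0,1]$.
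\end{proof}

\subsection{Joining the two families}

\begin{proof}[Proof of Lemma \ref{lm:paths}]
Let $(t_\lambda)$ now be given by Lemma \ref{lm:ell} for $h[t]$. Fix $c$ such that $\bar t:=t_{\tau+c}\geq s_\tau+1$ for all large $\tau$. All error terms below refer to $\tau\to\infty$. Put $q_\infty=\frac14h((1+b)^2\,\cdot,\cdot)$. When $t-\tau$ is bounded in $C^\infty$, we have
\begin{equation}\label{eq:asym}
h[t]=e^{2t}q_\infty+O(1),\qquad k[t]=e^{2t}q_\infty+O(1)\qquad\text{in }C^\infty.
\end{equation}

\emph{From $h$ to $h[\bar t\,]$.} Along $(t_\lambda)$ we have $\alpha+\omega(h[t])=\beta$. So $K>-1$, and by \eqref{eq:integrands} this path has $L_+=\int_S\int_0^{\bar t}\beta$.

\emph{From $k$ to $k[\bar t\,]$.} We first follow the solution of Lemma \ref{lm:par} up to time $\tau$. By \eqref{eq:ab} and the Gauss--Bonnet theorem, $\int_S\rho\,\alpha=\int_S\alpha$. So Jensen's inequality gives
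$$\int_S\dot s\sqrt\rho\;\alpha=\int_S\rho^{3/2}\alpha\geq\int_S\rho\,\alpha=\int_S\dot s\,\alpha.$$

We then follow $t=(1-r)s_\tau+r\bar t$, for $r\in[0,1]$. On this part $\rho=1+O(e^{-2\tau})$, so $K<1$ and
$$\sqrt\rho\;\alpha=\alpha+\frac12\big(\omega_0-\omega(k[t])\big)+O(e^{-2\tau}).$$
Let $\sigma=\lim(\bar t-\tau)$ and $\delta=\lim(\bar t-s_\tau)$. Since $\omega(h[\bar t\,])=\omega_0$, we have $\omega(e^{2\sigma}q_\infty)=\omega_0$. Hence $\omega_0-\omega(k[t])$ converges to $-(1-r)\Delta\delta\,da$, computed for $q_\infty$. On this part, therefore,
$$L_--\int_S\int_{s_\tau}^{\bar t}\alpha\ \longrightarrow\ \frac14\int_S|\nabla\delta|^2da\geq0.$$
So the whole path from $k$ to $k[\bar t\,]$ has $L_-\geq\int_S\int_0^{\bar t}\alpha-o(1)$. By \eqref{eq:ab}, the two paths built so far satisfy
\begin{equation}\label{eq:sofar}
L_++L_-\geq\frac12F(h[\bar t\,],k[\bar t\,])-\frac12F(h,k)-o(1).
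\end{equation}

\emph{Reaching a hyperbolic manifold.} Apply \eqref{eq:epstein} to $q=e^{2\sigma}q_\infty$, and let $\Omega'=\Omega_{\tau+1}$. Join $h[\bar t\,]$ to $I_{\tau+1}$ by
$$e^{2r}\big((1-r)h[\bar t\,]+re^{-2}I_{\tau+1}\big),\qquad r\in[0,1],$$
and join $k[\bar t\,]$ to $\III_{\tau+1}$ in the same way. By \eqref{eq:asym}, both paths have the form $e^{2\tau+2r}q+O(1)$. So $P-\mathrm{id}$ and $K$ are $O(e^{-2\tau})$, and
$$\sqrt{(1\pm K)\det P}=\frac12\tr P\pm\frac12K+O(e^{-4\tau}).$$
The curvature terms cancel in $L_++L_-$, by the Gauss--Bonnet theorem. So on this last part $L_++L_-$ is half the increase of the sum of the two areas, up to $O(e^{-2\tau})$.

At both ends the pair of metrics $(h',k')$ has $b'=b(h',k')=\mathrm{id}+O(e^{-2\tau})$. Since $\tr b'=1+\det b'-\det(b'-\mathrm{id})$, we have $F(h',k')=\area(h')+\area(k')+O(e^{-2\tau})$. So the last part contributes $\frac12\int_{\partial\Omega'}H\,da-\frac12F(h[\bar t\,],k[\bar t\,])+o(1)$. Together with \eqref{eq:sofar}, this proves the lemma.
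\end{proof}

\section{Smooth boundary}\label{sc:smooth}

\begin{proof}[Proof of Theorem \ref{tm:smooth}]
For any metric $g$ on $\bar M$, let $\eta_g=\tr b(g|_S,k)$ and
$$\mathcal F(g,u)=Y(g,u)+\frac12\int_S\eta_gu^2da_g.$$
If $g|_S=w^2h$, then $\eta_gw=\tr b(h,k)$. So Lemma \ref{lm:key} gives
\begin{equation}\label{eq:sup}
\sup_u\mathcal F(g,u)\geq\vol(\Omega)\qquad\text{for every metric }g.
\end{equation}
Under the hypotheses of the theorem, \eqref{eq:YQ} gives $\mathcal F(g,u)\leq\vol(g)-Q(g,u)$. This proves the inequality.

Assume that equality holds, and write $Q=Q(g,u)$. The integrals of $|\nabla u|^2$, $|u^2-1|$ and $|u^6-1|$ over $\bar M$, and that of $|u^2-1|$ over $S$, are $O(Q^{1/2}+Q)$. A maximizing sequence in \eqref{eq:sup} has $Q\to0$, so $\mathcal F(g,1)=\vol(\Omega)$. Let $g_s=g+s\kappa$, where $\kappa$ is a smooth symmetric tensor. The coefficients of $\mathcal F$ change by $O(s)$, so
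$$\mathcal F(g_s,u)-\mathcal F(g_s,1)\leq-Q+O(|s|)(Q^{1/2}+Q)\leq O(s^2),$$
uniformly in $u$. Applying \eqref{eq:sup} to $g_s$ gives $\mathcal F(g_s,1)\geq\mathcal F(g,1)-O(s^2)$. So $g$ is a critical point of $\mathcal F(\cdot,1)$.

By the first variation of the Hilbert--Einstein action, the derivative at $s=0$ is
$$\frac14\int_{\bar M}\Big\langle\Ric-\frac R2g-g,\kappa\Big\rangle dv+\frac14\int_S\big\langle(B-b)-\tr(B-b)\,\mathrm{id},\,\kappa|_S\big\rangle da,$$
where $b=b(g|_S,k)$. Hence $\Ric=-2g$ and $B=b$. So $g$ is a strongly convex hyperbolic metric with third fundamental form $k$, and Theorem \ref{tm:sch} applies.
\end{proof}

\section{Pleated boundary}

In this section we prove Theorem \ref{tm:main}.

\subsection{The length of the lamination}

\begin{lemma}\label{lm:core}
Let $C$ be a non-Fuchsian convex core with pleating lamination $l$. Let $g$ be a metric on $\bar M$, with $g|_S=w^2m$ and $m$ hyperbolic, and let $\eta>0$. Then
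$$\sup_u\Big\{Y(g,u)+\frac12\int_S\eta u^2da_g-\frac14\int_S(u\sqrt w-1)^2da_m\Big\}\geq\vol(C)+\frac12\int_S\eta w\,da_m-\frac12\ell_m(l).$$
\end{lemma}

\begin{proof}
Let $K\in(-1,0)$ and $h=m/|K|$. Let $k$ be the pull-back of $\III_K$ by the minimal Lagrangian map isotopic to the identity \cite{La2,BMS}. Then $b=b(h,k)$ is a Codazzi tensor with $\det b=1+K$, so \eqref{eq:gauss} holds. We apply Lemma \ref{lm:key} to $C_K\supset C$ and let $K\to-1$. Replacing the coefficient $\frac12$ by $\frac14$ absorbs the change from $h$ to $m$ in the last term of the supremum. It remains to show that $\limsup F(h,k)\leq\ell_m(l)$.

Let $\lambda_1\geq\lambda_2$ be the eigenvalues of $b$, and $(\theta_1,\theta_2)$ a corresponding $h$-orthonormal coframe. For the conformal structure of $h(b\,\cdot,\cdot)$, the traceless part of $k$ is $\frac12(\lambda_1-\lambda_2)(\lambda_1\theta_1^2-\lambda_2\theta_2^2)$. It is the real part of a holomorphic quadratic differential \cite{La2,BMS}. Since $\lambda_1\lambda_2$ is constant,
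$$\mu_K=\sqrt{(\lambda_1-\lambda_2)\lambda_1}\;|\theta_1|\qquad\text{and}\qquad\nu_K=\sqrt{(\lambda_1-\lambda_2)/\lambda_1}\;|\theta_2|$$
are transverse measured foliations. They satisfy $\mu_K\leq ds_k$, $\nu_K\leq ds_h$ and
$$i(\mu_K,\nu_K)=\int_S(\lambda_1-\lambda_2)\,da_h\geq F(h,k)-2\sqrt{1+K}\,\area(h).$$
By \eqref{eq:III}, both stay bounded as $K\to-1$, and any limits satisfy $i(\mu,\cdot)\leq i(l,\cdot)$ and $i(\nu,\cdot)\leq\ell_m$. So $i(\mu,\nu)\leq i(l,\nu)\leq\ell_m(l)$.
\end{proof}

\begin{lemma}\label{lm:length}
Let $m$ be a hyperbolic metric on $S$, and $\zeta>0$ a continuous function such that $\int_\gamma\zeta\,ds_m\geq i(l,\gamma)$ for all closed curves $\gamma$. Then $\int_S\zeta\,da_m\geq\ell_m(l)$.
\end{lemma}

\begin{proof}
We can assume that $S$ is connected. Geodesic currents of length $1$ form a compact set, on which the intersection number is continuous \cite{Bo}. So, given $\delta>0$, the function $\zeta+\delta$ satisfies the hypothesis for all laminations close to $l$. By density we can therefore assume that $l$ is a simple closed geodesic $c$ with weight $a$.

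Let $U$ be the set of unit normal vectors to $c$, with its length measure, of mass $2\ell_m(c)$. The cut locus of $c$ is a finite geodesic graph. From $v\in U$, follow the geodesic up to the cut locus, and come back to $c$ along the other minimizing segment. This is defined for all but finitely many $v$. Let $Tv\in U$ be the final velocity, and $G(v)$ the integral of $\zeta$ along this arc. The two segments are exchanged by the reflection in an edge of the cut locus, so $T$ preserves the measure. The area element at distance $t$ from $c$ is $\cosh t\geq1$, so $\int_UG\leq2\int_S\zeta\,da_m$.

Each arc lifts to an arc between two distinct lifts of $c$. So, if $T^nv$ points to the same side of $c$ as $v$, the first $n$ arcs and a segment of $c$ form a closed curve whose intersection number with $c$ is $n$. For such $n$,
$$\sum_{j<n}G(T^jv)\geq an-\int_c\zeta\,ds.$$
By Poincar\'e recurrence, almost every $v$ has infinitely many such $n$. Birkhoff's theorem gives $\int_UG\geq2a\,\ell_m(c)$.
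\end{proof}

\subsection{The inequality}

Let $C$ have pleating lamination $l$. Let $D$ be $l'$-bent for some lamination $l'$, with $R\geq-6$ on $D$. With the notation of Definition \ref{df:bent}, write $g_n|_S=w_n^2m_n$ with $m_n$ hyperbolic, and let $\eta_n=H+\epsilon_n$.

We have $\vol(g_n)\to\vol(D)$ and $R_{g_n}\geq-6-o(1)$, and the trace inequality holds uniformly in $n$. So \eqref{eq:YQ} gives
\begin{equation}\label{eq:upper}
Y(g_n,u)+\frac12\int_S\eta_nu^2da_{g_n}\leq\vol(D)-\frac12Q(g_n,u)+o(1),
\end{equation}
uniformly in $u$. Apply Lemma \ref{lm:core}, and Lemma \ref{lm:length} with $\zeta=\eta_nw_n$. We obtain functions $u_n$ such that
\begin{equation}\label{eq:stab}
\vol(D)-\vol(C)\geq\frac12\big(\ell_{m_n}(l')-\ell_{m_n}(l)\big)+\frac12Q(g_n,u_n)+\frac14\int_S(u_n\sqrt{w_n}-1)^2da_{m_n}-o(1).
\end{equation}
For $l'=l$ this proves the inequality of Theorem \ref{tm:main}.

\subsection{The equality case}

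Assume that $D$ is $l$-bent and locally convex, and that $\vol(D)=\vol(C)$.

\emph{The metric is hyperbolic.} Let $\kappa$ be a symmetric tensor with compact support in the interior of $D$. For large $n$ this support lies in the interior of $f_n(\bar M)$, so replacing $g$ by $g+s\kappa$ does not change the boundary data. Apply Lemmas \ref{lm:core} and \ref{lm:length} to the new metric, and estimate the left-hand side as in Section \ref{sc:smooth}, using \eqref{eq:upper}. The constants do not depend on $n$. In the limit, the change of $-\frac14\int_D(R+2)\,dv$ is at least $-O(s^2)$. So its derivative at $s=0$ vanishes, and $\Ric=-2g$ on $D$. Thus $D$ is a convex subset of a convex co-compact manifold marked by $\bar M$. It contains the convex core $C'$ of that manifold.

\emph{The domain is a convex core.} By \eqref{eq:stab} and the trace inequality, $u_n\to1$ in $L^2(da_{g_n})$ and $u_n\sqrt{w_n}\to1$ in $L^2(da_{m_n})$. The identity map from a fixed hyperbolic metric to $m_n$ is uniformly quasiconformal. By the area distortion theorem \cite{AIM}, the measures $da_{g_n}$ and $da_{m_n}$ are uniformly absolutely continuous with respect to each other. So $w_n\to1$ in measure for both. Since $da_{g_n}=w_n^2da_{m_n}$, lower semicontinuity of the perimeter gives
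$$\area(\partial D)\leq\liminf\area(S,g_n)\leq2\pi|\chi(S)|.$$
The nearest-point projection from $\partial D$ to $\partial C'$ is onto and $1$-Lipschitz, and it strictly decreases area outside $C'$. (If $C'$ is two-dimensional, its two sides are counted separately.) As $\partial C'$ has area $2\pi|\chi(S)|$, we get $D=C'$. In particular $C'$ is not Fuchsian. Let $m'$ be its induced metric and $l'$ its pleating lamination.

\emph{The metrics $m_n$ converge to $m'$.} Pass to a subsequence, and choose diffeomorphisms $\psi_n$ isotopic to the identity such that $\psi_n^*m_n$ converges smoothly to a hyperbolic metric $m_\infty$. The $\psi_n$ are uniformly quasiconformal, so we can assume that they converge uniformly. The differential of $f_n\circ\psi_n$ on $(S,m_\infty)$ has norm $(1+o(1))\,w_n\circ\psi_n$. This function is bounded in $L^2$ and tends to $1$ in measure, hence in $L^1$. So the limit map $(S,m_\infty)\to(\partial D,m')$ is $1$-Lipschitz. It respects the markings, so $m_\infty=m'$ in Teichm\"uller space \cite{Th}.

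\emph{The laminations agree.} For a non-Fuchsian convex core $C''$ with data $(m'',l'')$, set
$$\Phi(C'')=V^*(C'')+\frac12\ell_{m''}(l).$$
Apply \eqref{eq:stab} to the $l''$-bent domain $C''$, approximated by the domains $C''_K$. This gives $\Phi(C'')\geq\vol(C)$. Now apply \eqref{eq:stab} to the $l$-bent domain $D$, with $C'$ in place of $C$. This gives $\ell_{m'}(l)\leq\ell_{m'}(l')$, so $\Phi(C')\leq\vol(C')=\vol(C)$.

So $C'$ minimizes $\Phi$. By facts (a) and (b) of Section \ref{ssc:cores}, $d\ell(l)=d\ell(l')$ at $m'$. By fact (c), $l=l'$. Theorem \ref{tm:DS} shows that $D=C'$ is isometric to $C$ as a marked manifold. \qed

\section{Polyhedral boundary}

\subsection{The angles determine the volume}

\begin{lemma}\label{lm:polyvol}
Two polyhedral metrics $P,P'$ on $\bar M$ with the same cell decomposition and the same dihedral angles have the same volume.
\end{lemma}

\begin{proof}
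\emph{Smoothing.} We view $P$ inside its complete extension. Near a boundary point, $P$ is defined by inequalities $u_i\leq0$, one for each face through that point. Here $u_i$ is the hyperbolic sine of the signed distance to the plane of the face. Fix a smooth convex function $\xi$ that vanishes exactly on $(-\infty,0]$. The function $\Psi=\sum_i\xi(u_i/\epsilon)$ is well defined near $P$. Since $\Hess u_i=u_i\,g$, we have $\Hess\Psi\geq\Psi g$. So for small $\epsilon$ the set $P_\epsilon=\{\Psi\leq1\}$ is a strongly convex manifold, within distance $O(\epsilon)$ of $P$. Define $P'_\epsilon$ in the same way.

Fix a large constant $c$. Outside the $c\epsilon$-neighborhoods of the vertices, $\partial P_\epsilon$ consists of pieces of surfaces equidistant from the faces, and of strips along the edges. Each strip is locally invariant under translation along its edge. Its cross-section depends only on $\epsilon$ and on the dihedral angle.

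\emph{A comparison map.} Choose a cellular bi-Lipschitz homeomorphism $f:\partial P\to\partial P'$ that respects the markings and is a diffeomorphism on each face minus its vertices. We require two properties.
\begin{itemize}
\item Near each edge, $f$ has the form $(s,z)\mapsto(s,\varphi(z))$ in Fermi coordinates, where $z$ runs along the edge.
\item Near each vertex, $f$ has the form $(r,\vartheta)\mapsto(r,\psi(\vartheta))$ in polar coordinates, and it is an isometry on a thin sector around each edge.
\end{itemize}
Define $f_\epsilon:\partial P_\epsilon\to\partial P'_\epsilon$ as follows. On the equidistant pieces, lift $f$ by orthogonal projection. On the strips, keep the position in the cross-section and apply $\varphi$ along the edge. These definitions agree on overlaps. Near a vertex, after rescaling by $1/\epsilon$, the surfaces and the map already defined converge smoothly to Euclidean ones. So $f_\epsilon$ extends over the remaining discs to a diffeomorphism that is bi-Lipschitz uniformly in $\epsilon$.

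Let $U_\epsilon$ be the union of these discs. Let $g$ be the metric of $P_\epsilon$, and $k$ the pull-back by $f_\epsilon$ of the third fundamental form of $P'_\epsilon$. Set $e=(\tr b(g|_S,k)-H)^+$. On the equidistant pieces all principal curvatures are $O(\epsilon)$. On the strips, the principal curvatures of the cross-sections agree and the other ones are $O(\epsilon)$. So $e=O(\epsilon)$ outside $U_\epsilon$. On $U_\epsilon$, which has area $O(\epsilon^2)$, we have $e=O(1/\epsilon)$.

\emph{The estimate.} Let $h=w^{-2}g|_S$ solve \eqref{eq:gauss}. Lemma \ref{lm:key} with $\eta=H$, together with \eqref{eq:YQ} and the Cauchy--Schwarz inequality, gives
$$\vol(P'_\epsilon)-\vol(P_\epsilon)\leq\frac12\int_Sew\,da_h\leq O(\epsilon)\area_h(S)^{1/2}+O(1)\area_h(U_\epsilon)^{1/2}.$$

Outside $U_\epsilon$ the total $k$-area is $O(\epsilon)$. In the limit, the $k$-area of the disc at a vertex is at most the area of the polar polygon of that vertex of $P'$. This is less than $2\pi$, since the polygon lies in an open hemisphere. In particular $\area_h(S)=\area_k(S)+2\pi|\chi(S)|$ is bounded. Moreover $K_h^+da_h\leq da_k$. So there is $\delta>0$ such that $\int K_h^+da_h\leq2\pi-\delta$ on a disc of fixed small $g$-radius around each vertex.

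The complement of $U_\epsilon$ in such a disc is an annulus whose modulus tends to infinity and whose $h$-area is bounded. So it contains an essential simple closed curve of $h$-length $L\to0$. By Alexandrov's isoperimetric inequality \cite[\S2]{BZ}, this curve encloses an $h$-area at most $L^2/2\delta$. Hence $\area_h(U_\epsilon)\to0$, and $\vol(P')\leq\vol(P)$. The opposite inequality follows by symmetry.
\end{proof}

\subsection{From the volume to the metric}

The last step follows Belletti \cite{Be}, who showed that, for polyhedra in $\HH^3$, equality of volumes implies rigidity. See also \cite[\S2.2]{LX}.

\begin{proof}[Proof of Theorem \ref{tm:poly}]
Triangulate the faces of $P$ and $P'$ by the same diagonals. If there are $n$ vertices, the triangulation has $3n+3|\chi(S)|$ edges. This is also the dimension of the space of convex co-compact structures with $n$ marked points. Each point of that space close to $P$ defines a domain bounded by geodesic triangles, and its signed exterior dihedral angles are smooth functions of the point.

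Consider a first-order deformation of $P$ that fixes all these angles. The angles at the diagonals stay zero, so the faces stay planar to first order. Doubling gives an infinitesimal deformation of a closed hyperbolic cone-manifold that fixes its singular graph and its cone angles, which are less than $2\pi$. Every such deformation is trivial, by \cite[Theorem 1]{MM}. So the angles are local coordinates near $P$, and similarly near $P'$.

Let $P(\theta)$ and $P'(\theta)$ be the two resulting families. On the open set where the angles at all diagonals are positive, both are polyhedral metrics with the same triangulation. They have the same volume by Lemma \ref{lm:polyvol}. The Schl\"afli formula $d\vol=\frac12\sum_e\ell_e\,d\theta_e$ shows that they have the same edge lengths. By continuity, so do the triangulations of $P$ and $P'$.

The boundaries of $P$ and $P'$ are thus made of congruent triangles that meet at equal angles. So the complements of $P$ and $P'$ in their complete extensions are isometric, compatibly with the markings. In particular the conformal structures at infinity agree, and the Ahlfors--Bers theorem gives a marked isometry between the complete extensions. Isotopic conformal maps between closed surfaces of genus at least 2 are equal. So this isometry extends the one between the complements, and it sends $P$ to $P'$.
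\end{proof}

\end{document}
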